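# A discontinuous shape transition for the membrane shape equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Canham's problem for vesicles of spherical topology has a reduced volume at which the minimizer is not unique. Above this value every minimizer is a prolate surface of revolution. At this value a prolate minimizer coexists with one that is not prolate. This disproves the uniqueness conjecture of Yu and Chen. The main tool is a stability theorem for prolate solutions of the membrane shape equation, which requires no closeness to a sphere.

## 1. Introduction

A vesicle is a closed lipid membrane whose area and enclosed volume are essentially fixed. In the model of Canham [C], Helfrich [H] and Evans [E], it is a surface $\Sigma\subset\mathbb R^3$ that minimizes $\int_\Sigma(H-c)^2\,d\mu$ at given area $|\Sigma|$ and volume $V$. Here $H$ is the mean curvature, equal to $1$ on the unit sphere, and $2c$ is the spontaneous curvature. Equilibria are critical points of
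$$\mathcal F(\Sigma)=\int_\Sigma(H^2-2cH-\Lambda)\,d\mu+PV,$$
where $\Lambda$ and $P$ are Lagrange multipliers. They solve the *membrane shape equation* [OH]
$$\Delta H+2H(H^2-K)+2cK+2\Lambda H=P,\tag{1.1}$$
where $K$ is the Gauss curvature.

The case $c=0$ is *Canham's problem*. In genus zero, one minimizes $W=\int H^2d\mu$ among smooth embedded spheres of given *reduced volume*
$$v=6\sqrt\pi\,V|\Sigma|^{-3/2}\in(0,1].$$
Schygulla [S] proved that minimizers exist for every $v$. What is known about their shapes comes mostly from computation. Seifert, Berndl and Lipowsky [SBL] compared rotational solutions numerically. They found prolate shapes for $v>0.65$, followed by jumps to biconcave discs and then to stomatocytes. On the other hand, Yu and Chen [YC, Conjecture 1.1] conjectured that for every $v$ the minimizer is unique up to similarity and is a surface of revolution.

We decide the uniqueness question. On an embedded sphere of revolution, let $\kappa$ and $k$ be the principal curvatures along the meridians and the parallels. Call the surface *prolate* if $k>\kappa$ away from the poles, and *oblate* if $k<\kappa$ there. Prolate surfaces need not be convex: dumbbells are allowed.

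**Theorem 1.** *There is $v_*\in(\sqrt2-1,1)$ for which Canham's problem in genus zero has the following properties.*

1. *For $v_*<v<1$, every minimizer is a prolate surface of revolution with $H>0$. For $v$ close to $1$, it is unique up to similarity.*
2. *For $v=v_*$, there are a prolate minimizer and a minimizer that is not prolate. In particular, uniqueness fails.*
3. *The prolate minimizers form an open and closed subset, in the smooth topology, of the set of minimizers with $0<v<1$. None has $v\le\sqrt2-1$. Hence minimizers cannot be chosen to depend continuously on $v$.*

No symmetry is imposed on the competitors. The difficulty is that minimizers might leave the prolate family continuously, by losing their rotational symmetry. The next theorem excludes this. Let $Q$ be the second variation of $\mathcal F$. Call a normal variation $\xi$ of a surface of revolution *symmetry-breaking* if it has mean zero on every parallel. Such variations preserve area and volume to first order.

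**Theorem 2.** *Let $\Sigma$ be a non-round embedded sphere of revolution solving (1.1), and let $R$ be its largest distance from the axis.*

1. *If $Q\ge0$ on symmetry-breaking variations, then $\Sigma$ is prolate or oblate.*
2. *Suppose that $\Sigma$ is prolate, $c\ge0$ and $\Lambda+2c/R\ge0$. Then $H>0$, and $Q(\xi)\ge0$ for every symmetry-breaking $\xi$. Equality holds only for normal components of infinitesimal rigid motions.*

Rigorous information about the shapes of genus zero minimizers has so far concerned the two ends of the range of $v$. Kuwert and Li [KL] showed that a catenoidal neck forms as $v\to0$. Nagasawa and Takagi [NT] studied the solutions bifurcating from the sphere, where the preference for prolate shapes is classical [OH]. Metsch [M] studied minimizers within the rotational class. Away from the sphere, stability under non-rotational perturbations was investigated numerically [JSWW]. To our knowledge, neither a discontinuous transition nor a stability result such as Theorem 2 had been proved.

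Our starting point is the work of Jensen, Musso and Nicolodi [JMN]. They solved the Cauchy problem for (1.1) along a curvature line free of umbilics, and showed that local solutions depend on four arbitrary functions. We use the opposite phenomenon at an umbilic. On a closed rotational solution, $k-\kappa$ satisfies a homogeneous linear equation, whose Cauchy problem at a pole has only one free constant. A prolate solution therefore carries a positive solution of a linear equation. We use this solution to write $Q$ as an integral of nonnegative terms. Theorem 1 then follows from compactness and connectedness.

Section 2 collects variation formulas and known results. Section 3 derives the linear equation. Sections 4 and 5 prove Theorems 2 and 1, and Section 6 discusses examples.

## 2. Background material

### 2.1. The second variation

Let $\nu$ be the outward normal, $A$ the second fundamental form, $A^\circ$ its trace-free part, and $L=\Delta+|A|^2$. Under a variation with velocity $\xi\nu$,
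$$\dot H=-\tfrac12L\xi,\qquad \dot K=-\operatorname{div}(H\nabla\xi-A^\circ\nabla\xi)-2HK\xi,$$
$$\dot\Delta u=-2\xi\,A\cdot\nabla^2u-2A^\circ(\nabla\xi,\nabla u)-2\xi\,\nabla H\cdot\nabla u .$$
The gradient of $\mathcal F$ is $P$ minus the left side of (1.1). Its linearization is
$$\mathcal J\xi=\tfrac12\Delta L\xi-\dot\Delta H+(3H^2-K+\Lambda)L\xi+2(H-c)\dot K .$$
At a solution, $Q(\xi)=\int\xi\mathcal J\xi\,d\mu$. Integration by parts gives
$$Q(\xi)=\int\Big\{\tfrac12(L\xi)^2+(H^2-\Lambda-2cH)|\nabla\xi|^2-2(H-c)A^\circ(\nabla\xi,\nabla\xi)+b\,\xi^2\Big\}d\mu,\tag{2.1}$$
where
$$b=\Delta(H^2)+2A^\circ\cdot\nabla^2H+(H^2+\Lambda)|A|^2-4(H-c)HK.$$
Normal components of Killing fields lie in the kernel of $\mathcal J$.

### 2.2. Minimizers

We use the following results.

**(a)** [S] The minimum $\beta(v)$ in Canham's problem is attained by a smooth embedded sphere. The function $\beta$ is continuous and strictly decreasing on $(0,1]$, and $\beta(v)\to8\pi$ as $v\to0$. In particular $\beta<8\pi$.

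**(b)** [LY, Si] A closed immersed surface with $W<8\pi$ is embedded. Every closed surface satisfies, for every ball $B_\rho$,
$$|\Sigma\cap B_\rho|\le\tfrac14W\rho^2+\rho\int_{\Sigma\cap B_\rho}|H|\,d\mu.\tag{2.2}$$

**(c)** [KS, Theorem 2.10] There are $\varepsilon_0,C>0$ such that a properly immersed Willmore surface with $\int_{B_\rho}|A|^2<\varepsilon_0$ satisfies $\sup_{B_{\rho/2}}|A|\le C\rho^{-1}\|A\|_{L^2(B_\rho)}$.

Put $I=-\frac23\log v=\log|\Sigma|-\frac23\log V+\text{const}$.

**Lemma 3.** *A minimizer with $v<1$ solves (1.1) with $c=0$ and $P=2\Lambda|\Sigma|/(3V)$. Moreover $0\le\Lambda|\Sigma|\le C$ for a universal constant $C$.*

*Proof.* By Alexandrov's theorem $H$ is not constant, so $\delta I\ne0$. Hence $\delta W=\lambda\,\delta I$ for some $\lambda$. This is the stated equation, with $\lambda=\Lambda|\Sigma|$. Since $\beta$ increases with $I$, we have $\lambda\ge0$.

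Let $e_1,e_2$ be orthonormal eigenvectors for the two largest eigenvalues of $\int\nu\otimes\nu\,d\mu$, and put $S=e_1\otimes e_2+e_2\otimes e_1$. The surfaces $e^{tS}\Sigma$ have constant volume and area $\int|e^{-tS}\nu|\,d\mu$. At $t=0$ we get $I'=0$ and
$$I''\ge|\Sigma|^{-1}\int|S\nu|^2d\mu\ge\tfrac23.$$
Also $|W''|\le C\int|A|^2=C(4W-8\pi)\le24\pi C$. The second order condition for a constrained minimum is $W''-\lambda I''\ge0$, and this bounds $\lambda$. ∎

## 3. Rotational solutions

### 3.1. The structure equations

Let $\Sigma$ be an embedded sphere of revolution. Parametrize its profile $(r,z)$ by arc length $s\in[0,\ell]$, starting at the lower pole, and let $\theta$ be the angle of rotation. Write $r'=\cos\psi$ and $z'=\sin\psi$ with $\psi(0)=0$. Embeddedness gives $\psi(\ell)=\pi$. Then $\kappa=\psi'$ and $k=\sin\psi/r$. Set
$$q=\tfrac12(k-\kappa),\qquad x=r'/r,\qquad n=k^2-q^2,\qquad\sigma=\Lambda+2ck.$$
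We have
$$H=k-q,\qquad K=k^2-2kq,\qquad r^{-2}=x^2+k^2,$$
and the Codazzi and Gauss equations read
$$k'=-2qx,\qquad x'=-x^2-K.\tag{3.1}$$

### 3.2. The linear equation

**Lemma 4.** *If $\Sigma$ solves (1.1), then*
$$xH'+(\Lambda-Hq)k+ck^2=P/2,\tag{3.2}$$
$$H''-xH'=-2q(n-\sigma),\tag{3.3}$$
$$q''+xq'+\big(2q^2+4kq+2\sigma-4r^{-2}\big)q=0.\tag{3.4}$$
*If $\Sigma$ is not round, the zeros of $q$ in $(0,\ell)$ are simple, and $q/r^2$ has nonzero limits at both poles.*

*Proof.* Equation (3.2) is the known first integral [ZL]. Indeed, by (3.1),
$$\Big(r^2\big[xH'+(\Lambda-Hq)k+ck^2-\tfrac P2\big]\Big)'=rr'\big(\Delta H+2Hq^2+2cK+2\Lambda H-P\big)=0,$$
and the differentiated expression vanishes at a pole. Subtracting twice (3.2) from (1.1) gives (3.3). Substituting $H'=-q'-2qx$ in (3.3) gives (3.4).

Regard (3.4) as a linear equation for $q$ with given coefficients. A double zero in $(0,\ell)$ forces $q\equiv0$. Near $s=0$ we have $q=s^2\tilde q$ with $\tilde q$ smooth and even, and
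$$\tilde q''+(5/s+O(s))\tilde q'+O(1)\tilde q=0.$$
If $\tilde q(0)=0$, Gronwall's inequality gives $q\equiv0$. The other pole is treated in the same way. Finally, $q\equiv0$ means that $\Sigma$ is round. ∎

### 3.3. Prolate solutions

On a prolate solution define $p=-H'/q$. By Lemma 4, $p=O(1/r)$ at the poles. Equations (3.1)–(3.3) give
$$q'=q(p-2x),\qquad p'=-p^2+3xp+2(n-\sigma),\qquad\sigma'=-4cqx,\tag{3.5}$$
$$q(xp+Hk)=\Lambda k+ck^2-P/2.\tag{3.6}$$

**Lemma 5.** *Under the hypotheses of Theorem 2(2), $0<q<k$ and $xp+Hk>0$ on $(0,\ell)$, and $H>0$ on $\Sigma$.*

*Proof.* At an interior point with $\sin\psi=0$ we have $\psi'=-2q<0$. Thus $\psi$ can cross a multiple of $\pi$ only downwards. Since it runs from $0$ to $\pi$, it follows that $0<\psi<\pi$ on $(0,\ell)$. Hence $k>0$ there.

By (3.1), the poles are strict local maxima of $k$. So $k$ attains its minimum at an interior point $s_1$, where $x=0$ and $k''=2qK\ge0$. At this point $\kappa\ge0$, so $H>0$. Also $k(s_1)=1/r(s_1)\ge1/R$.

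The right side of (3.6) is a nondecreasing function of $k\in[1/R,\infty)$. It is therefore smallest at $s_1$, where it equals $qHk>0$. This proves $xp+Hk>0$.

At the poles $H=k>0$. At an interior minimum of $H$ we have $p=0$, so $Hk>0$. Thus $H>0$ everywhere, which means $q<k$. ∎

**Lemma 6.** *A prolate minimizer of Canham's problem has $H>0$ and $W>\pi(v+1/v)^2$. Consequently $v>\sqrt2-1$.*

*Proof.* By Lemma 3, Lemma 5 applies. Equation (3.6) gives $\Lambda\big(k-|\Sigma|/(3V)\big)>0$, so
$$J:=\int k^2d\mu>\frac{|\Sigma|^3}{9V^2}=\frac{4\pi}{v^2}.$$
Since $\int k\kappa\,d\mu=4\pi$, we have $\int\kappa^2d\mu\ge16\pi^2/J$. Therefore
$$W\ge2\pi+\tfrac14\big(J+16\pi^2/J\big)>\pi(v+1/v)^2.$$
Now use $W<8\pi$. ∎

## 4. Stability

We first prove part (2) of Theorem 2.

### 4.1. Fourier modes

Distinct Fourier modes in $\theta$ are orthogonal for $Q$. It therefore suffices to consider $\xi=f(s)\cos m\theta$ with $m\ge1$; the sine modes behave identically. For smooth $\xi$, the function $f/r^m$ is smooth at the poles.

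Write $F\doteq G$ if $F-G=(rS)'/r$, where $rS$ vanishes at the poles. Then $F$ and $G$ have the same integral against $r\,ds$. In each use below the boundary terms vanish, because $f=O(r^m)$ and $p,x=O(1/r)$.

In (2.1) we have
$$A^\circ\cdot\nabla^2H=-q(H''-xH')=2q^2(n-\sigma),\qquad \Delta(H^2)f^2\doteq4Hqp\,ff'.$$
Hence $Q(\xi)=\pi Q_m(f)$, where $Q_m(f)=\int_0^\ell\mathcal Q_m\,r\,ds$ and
$$\begin{aligned}\mathcal Q_m={}&\tfrac12(L_mf)^2+(n-\sigma)f'^2+\big(H(k-3q)-\sigma+4cq\big)\frac{m^2f^2}{r^2}+4Hqp\,ff'\\&+\big(2\sigma K-4ck^2q-2kH(k^2-3kq-2q^2)\big)f^2.\end{aligned}\tag{4.1}$$
Here $L_mf=f''+xf'-m^2r^{-2}f+(2k^2-4kq+4q^2)f$.

For any $\phi$, equation (3.5) gives
$$p\phi\phi'\doteq-\tfrac12(p'+xp)\phi^2=\big(\tfrac12p^2-2xp-n+\sigma\big)\phi^2.\tag{4.2}$$

### 4.2. The mode $m=1$

Put $\phi=f'-xf$. Then $L_1f=\phi'+2x\phi+(4q^2-2kq)f$. By (4.2),
$$\tfrac12(L_1f)^2\doteq\tfrac12(L_1f-p\phi)^2+(\sigma-n)\phi^2+(4q^2-2kq)p\,\phi f.$$
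Substitute this and $f'=\phi+xf$ in (4.1). The terms in $\phi^2$ cancel. The coefficient of $\phi f$ is $2\gamma$, where $\gamma=kqp+x(n-\sigma)$. The coefficient of $f^2$ is
$$4Hqxp+2x^2(H^2-\sigma+2cq)+(4kq-k^2)(n-\sigma),$$
which equals $\gamma'+3x\gamma$ by (3.1) and (3.5). Since $2\gamma\phi f+(\gamma'+3x\gamma)f^2=(r\gamma f^2)'/r$, we obtain
$$Q_1(f)=\tfrac12\int_0^\ell(L_1f-p\phi)^2\,r\,ds\ge0.\tag{4.3}$$

Equality is a second order linear equation for $f$. Two independent solutions are $\sin\psi$ and $z\sin\psi+r\cos\psi$, which come from a horizontal translation and a rotation about a horizontal axis. Thus equality holds only for rigid motions.

### 4.3. The modes $m\ge3$

Put $g=f/r$. Then $L_1f=r(g''+3xg')+(4q^2-2kq)f$, so
$$-r^{-2}fL_1f\doteq g'^2-(k-2q)^2g^2.$$
It follows from (4.1) that
$$Q_m(f)=Q_1(f)+(m^2-1)\int_0^\ell\Big\{g'^2+\frac{m^2-1}{2r^2}g^2-(q^2+\sigma-4cq)g^2\Big\}r\,ds.\tag{4.4}$$
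Because $q$ is a positive solution of (3.4),
$$\int_0^\ell\Big\{g'^2+\frac{4g^2}{r^2}-2(q^2+2kq+\sigma)g^2\Big\}r\,ds=\int_0^\ell\Big(g'-\frac{q'}{q}g\Big)^2r\,ds\ge0.$$
The integral in (4.4) is therefore at least
$$\int_0^\ell\Big\{\tfrac12g'^2+\frac{m^2-5}{2r^2}g^2+2q(k+2c)g^2\Big\}r\,ds.$$
Together with (4.3), this shows that $Q_m(f)>0$ for $m\ge3$ and $f\ne0$.

### 4.4. The mode $m=2$

This is the delicate mode, since it becomes neutral as $\Sigma$ approaches a sphere. Put
$$\phi=f'-2xf,\qquad w=L_2f-p\phi+4k^2f.$$
Then $L_2f=\phi'+3x\phi-4nf$, and
$$\tfrac12(L_2f)^2=\tfrac12w^2+(p\phi-4k^2f)L_2f-\tfrac12(p\phi-4k^2f)^2.$$
Use (4.2) and the relation $k^2f\phi'\doteq-k^2\phi^2+(4kq-3k^2)x\,\phi f$. This gives
$$\tfrac12(L_2f)^2\doteq\tfrac12w^2+(xp+3k^2+q^2+\sigma)\phi^2+(4q^2p-16kqx)\phi f+(8k^4-16k^2q^2)f^2.$$
Adding the other terms of (4.1), with $f'=\phi+2xf$, we find
$$\begin{aligned}\mathcal Q_2\doteq{}&\tfrac12w^2+(xp+4k^2)\phi^2+\big[4kqp+4x(n-4kq-\sigma)\big]\phi f\\&+\big[8Hqxp+8x^2(H^2-\sigma+2cq)\big]f^2\\&+\big[10k^4-8k^3q-6k^2q^2-4kq^3-2\sigma(k^2+2kq)+12ck^2q\big]f^2.\end{aligned}$$

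Now add the total derivative $(r\gamma f^2)'/r=2\gamma\phi f+(\gamma'+5x\gamma)f^2$, this time with
$$\gamma=-2k^2p+2x(3k^2-2kq+3q^2+\sigma).$$
By (3.1) and (3.5),
$$\begin{aligned}\gamma'+5x\gamma={}&2k^2p^2-4(4k^2-kq-3q^2)xp+8(3k^2-4kq+q^2+\sigma-cq)x^2\\&-4k^2(n-\sigma)-2K(3k^2-2kq+3q^2+\sigma).\end{aligned}$$
All explicit occurrences of $\sigma$ cancel, and we arrive at the key identity
$$\mathcal Q_2\doteq\tfrac12w^2+(xp+Hk)\phi^2+T(\phi,xf,pf)+4q\big(2kH^2+2cx^2+3ck^2\big)f^2,\tag{4.5}$$
where
$$T(\phi,X,Z)=2k^2Z^2-4kH\phi Z-4H(4k+q)XZ+k(3k+q)\phi^2+8H(2k-q)(\phi X+2X^2).$$

By Lemma 5, $t=q/k$ lies in $(0,1)$. Completing the square in $Z$ gives
$$\begin{aligned}k^{-2}T={}&2\big(Z-(1-t)(\phi+(4+t)X)\big)^2\\&+(1+5t-2t^2)\phi^2+4t(1-t^2)\phi X+2t^2(1-t)(7+t)X^2.\end{aligned}\tag{4.6}$$
The form on the second line is positive definite. Indeed, its discriminant condition reduces to
$$2(1-t)(1+t)^2<(7+t)(1+5t-2t^2),$$
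and here the left side is at most $4$ while the right side is at least $7$.

Lemma 5 also gives $xp+Hk>0$. Thus every term on the right of (4.5) is nonnegative, and
$$Q_2(f)\ge8\int_0^\ell kqH^2f^2\,r\,ds>0\qquad(f\ne0).$$
This proves Theorem 2(2).

### 4.5. Umbilic parallels

Part (1) is an instance of Jacobi's conjugate point argument. Suppose that $q(s_0)=0$ with $0<s_0<\ell$. For constants $a_1,a_2$, the function $rg\cos\theta$ with
$$g=a_1k+a_2(zk+\cos\psi)$$
is the normal component of a Killing field. We compute
$$g'=2qh,\qquad h=-a_1x+a_2(\sin\psi-xz).$$
The linear map $(a_1,a_2)\mapsto(g,h)$ has determinant $1/r$. So we can arrange $g(s_0)=0$ and $h(s_0)\ne0$. Then $g'(s_0)=0$, while $g''(s_0)\ne0$ by Lemma 4.

Let $\xi=rg\cos\theta$ for $s\le s_0$, and $\xi=0$ for $s\ge s_0$. This is a symmetry-breaking $W^{2,2}$ function with $Q(\xi)=0$. If $Q\ge0$ on such functions, then orthogonality of the Fourier modes shows that $\mathcal J\xi=0$ weakly. Hence $\xi$ is smooth, contradicting $g''(s_0)\ne0$. So $q$ has no interior zero, and Theorem 2 is proved. ∎

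## 5. The proof of Theorem 1

Throughout this section $c=0$.

### 5.1. Compactness

**Lemma 7.** *Let $\Sigma_j$ be minimizers of area $4\pi$ with reduced volumes $v_j<1$ and $v_j\to v\in(0,1]$. After translations, a subsequence converges smoothly and with multiplicity one to a minimizer of reduced volume $v$.*

*Proof.* The multipliers are bounded by Lemma 3. A bound on $|A|$ then gives bounds on all its derivatives: on local graphs, apply elliptic estimates alternately to (1.1) and to the equation prescribing $H$. By Langer's compactness theorem [L], a subsequence then converges smoothly to an immersed sphere. The limit has $W=\beta(v)<8\pi$, so it is embedded and minimizing. It remains to bound $|A|$.

Suppose that $\max|A|=1/\varepsilon_j\to\infty$, with the maximum attained at the origin. By (2.2) and the same estimates, a subsequence of $\Sigma_j/\varepsilon_j$ converges locally smoothly to a properly immersed Willmore surface $\hat\Sigma$. It satisfies $|A|(0)=1$ and $\int|A|^2\le24\pi$. Its component through the origin is noncompact, since $\Sigma_j$ is connected and has area $4\pi$.

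Since $H\in L^2(\hat\Sigma)$, inequality (2.2) gives
$$\limsup_{\rho\to\infty}\rho^{-2}|\hat\Sigma\cap B_\rho|\le\beta(v)/4<2\pi.$$
By (c), $|y|\,|A|(y)\to0$ as $|y|\to\infty$. Along a sequence $\rho\to\infty$, the surfaces $\hat\Sigma/\rho$ therefore converge in $C^2$, away from the origin, to a union of planes. The area bound leaves exactly one plane, of multiplicity one. This plane passes through the origin, because the noncompact component meets every sphere about the origin.

Let $o(1)$ denote errors that vanish as first $j\to\infty$ and then $\rho\to\infty$. Near the shell $B_{2\rho}\setminus B_\rho$, the surface $\Sigma_j/\varepsilon_j$ is a single annular graph with scale-invariant $C^2$ norm $o(1)$. The part $D_j$ inside $B_\rho$ is bounded by one curve. It is thus a disc, because $\Sigma_j$ is a sphere. Gauss–Bonnet gives $\int_{D_j}K=o(1)$, and hence
$$\int_{D_j}H^2=\tfrac14\int_{D_j}|A|^2+\tfrac12\int_{D_j}K\ge\eta-o(1),\qquad\eta=\tfrac14\int_{\hat\Sigma\cap B_1}|A|^2>0.$$

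Fix $\rho$ large. Replace $D_j$ by a flat disc, cutting off the graph function in the shell. For large $j$, this produces embedded spheres with $W\le\beta(v_j)-\eta/2$. Their reduced volumes tend to $v$, since the change takes place in balls of radius $O(\rho\varepsilon_j)$. This contradicts the continuity of $\beta$. ∎

### 5.2. Nearly spherical minimizers

The next lemma combines Lemma 7 with the standard bifurcation analysis at the sphere (compare [OH, NT]).

**Lemma 8.** *For $v<1$ close to $1$, the minimizer is unique up to similarity and is prolate.*

*Proof.* By Lemma 7, such minimizers are smoothly close to a round sphere. After a translation and a dilation, they have the form $\{e^{u(y)}y:y\in S^2\}$, where $u$ is small and orthogonal to the spherical harmonics of degree at most one. Let $\langle\cdot\rangle$ denote the mean over $S^2$. Then
$$W=4\pi+4\pi\big\langle\tfrac14(\Delta u)^2-\tfrac12|\nabla u|^2\big\rangle+O(\|u\|_{C^2}^4),$$
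$$I=\big\langle\tfrac12|\nabla u|^2-u^2\big\rangle+\big\langle u|\nabla u|^2-\tfrac53u^3\big\rangle+O(\|u\|_{C^2}^4).$$
There is no cubic term in $W$, since inversion preserves $W$ and sends $u$ to $-u$.

Each minimizer is critical for $W-\lambda I$, with $\lambda$ bounded. On harmonics of degree $l$, the quadratic part of this functional is
$$\big(l(l+1)-2\big)\big(\pi l(l+1)-\lambda/2\big)\langle u^2\rangle.$$
Take any sequence of minimizers with $v\to1$. By elliptic estimates, along a subsequence $u/\|u\|_{L^2}$ converges smoothly to a harmonic of some degree $l\ge2$. Both $\lambda$ and $(W-4\pi)/I$ then tend to $2\pi l(l+1)$. Let $P_2$ be the zonal harmonic $\frac12(3y_3^2-1)$. The competitors $u=\varepsilon P_2$ have $(W-4\pi)/I\to12\pi$. Hence $l=2$ and $\lambda\to12\pi$.

Apply Lyapunov–Schmidt reduction in $C^{4,\alpha}$ near $(u,\lambda)=(0,12\pi)$. The critical points have the form $u=Y+\zeta(Y,\lambda)$, where $Y$ has degree two. The map $\zeta=O(|Y|^2)$ is smooth and $O(3)$-equivariant, with values orthogonal to the harmonics of degree at most two. Since $\langle Y|\nabla Y|^2\rangle=3\langle Y^3\rangle$, the harmonic $Y$ is critical for a smooth invariant function
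$$F(Y,\lambda)=4\pi+(24\pi-2\lambda)\langle Y^2\rangle-\tfrac43\lambda\langle Y^3\rangle+O(|Y|^4).$$

Rotate so that $Y=\sum a_iy_i^2$ with $\sum a_i=0$. Then $\langle Y^3\rangle=\frac8{105}\sum a_i^3$, and $F$ is symmetric in the $a_i$. By this symmetry there are smooth functions $G_{12},G_{13},G$ with
$$(\partial_1-\partial_j)F=(a_1-a_j)G_{1j}\quad(j=2,3),\qquad G_{12}-G_{13}=(a_2-a_3)G.$$
The cubic term shows that $G\ne0$ near $Y=0$. At a critical point, two of the $a_i$ therefore coincide. After a further rotation $Y=\varepsilon P_2$, and $u$ is rotationally symmetric by equivariance.

Both this surface and the competitors $u=\varepsilon P_2$ satisfy
$$I=2\varepsilon^2\langle P_2^2\rangle+O(\varepsilon^3),\qquad W=4\pi+12\pi I-16\pi\varepsilon^3\langle P_2^3\rangle+O(\varepsilon^4).$$
Since $\langle P_2^3\rangle>0$, comparison at equal $I$ forces $\varepsilon>0$ for a minimizer.

The equation $\varepsilon^{-1}\partial_\varepsilon F=0$ determines $\lambda$ as a smooth function of $\varepsilon$. Along the resulting curve, $I$ is strictly increasing for small $\varepsilon>0$. This proves uniqueness. Finally, linearizing the principal curvatures gives $q=\frac32\varepsilon r^2(1+O(\varepsilon))$, so the minimizer is prolate. ∎

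### 5.3. The transition

Let $\mathcal M$ be the set of minimizers of area $4\pi$ with $0<v<1$, modulo rigid motions and with the smooth topology. Let $\mathcal P\subset\mathcal M$ consist of the prolate ones.

**Lemma 9.** *$\mathcal P$ is open and closed in $\mathcal M$.*

*Proof.* A limit of prolate minimizers in $\mathcal M$ is a non-round surface of revolution with $q\ge0$. By Lemma 4 it is prolate. Thus $\mathcal P$ is closed.

Now let $\Sigma_j\to\Sigma\in\mathcal P$. The multipliers converge too, since $H$ is not constant on $\Sigma$. Let $\mathcal K$ be the space of normal components of Killing fields on $\Sigma$. By the implicit function theorem, after small rigid motions $\Sigma_j$ is the normal graph over $\Sigma$ of a function $u_j\to0$ that is $L^2$-orthogonal to $\mathcal K$.

Put $\xi_j=\partial_\theta u_j$. This function is symmetry-breaking. It is orthogonal to $\mathcal K$, because rotations about the axis preserve $\mathcal K$. Rotations also preserve (1.1). Hence $\xi_j$ solves a linear elliptic equation whose coefficients converge smoothly to those of $\mathcal J$.

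Suppose that $\xi_j\neq0$ for infinitely many $j$. Then a subsequence of $\xi_j/\|\xi_j\|_{L^2}$ converges smoothly to a nonzero symmetry-breaking function $\xi\perp\mathcal K$ with $\mathcal J\xi=0$. This contradicts Theorem 2(2), which applies because $\Lambda\ge0$.

So $\Sigma_j$ is a surface of revolution for large $j$. Its function $q/r^2$ converges uniformly to that of $\Sigma$, which has a positive minimum by Lemma 4. Thus $\Sigma_j\in\mathcal P$. ∎

We can now complete the proof. Lemmas 6 and 9 give assertion (3). The failure of a continuous choice follows because, by Lemma 8, such a choice would be prolate near $v=1$ and hence for all $v$. Define
$$v_*=\sup\{v(\Sigma):\Sigma\in\mathcal M\setminus\mathcal P\}.$$
Lemmas 6 and 8 show that $\sqrt2-1\le v_*<1$, and they give assertion (1).

The set $\mathcal M\setminus\mathcal P$ is closed, so by Lemma 7 it contains a minimizer of reduced volume $v_*$. The minimizers with $v>v_*$ lie in the closed set $\mathcal P$. Letting $v$ decrease to $v_*$, Lemma 7 yields a prolate minimizer of reduced volume $v_*$. This proves (2). Applying Lemma 6 to this minimizer gives $v_*>\sqrt2-1$. ∎

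## 6. Examples

The following computations are not used above. They compare the identities of Section 4 with known formulas.

### 6.1. Cylindrical membranes

Take $c=0$ and the cylinder of radius one, so that $k=1$, $q=H=\frac12$ and $x=p=0$. Equations (3.2) and (3.4) hold with $\Lambda=\frac34$ and $P=1$. For $f=1$, formula (4.1) gives
$$\mathcal Q_m=\tfrac12(m^2-1)^2-P(m^2-1).$$
This is the classical second variation of an elastic ring under pressure. For $m=2$ it equals $\frac32$, as does the right side of (4.5).

### 6.2. Negative spontaneous curvature

Identity (4.5) holds for every $c$. Consider a smooth family of rotational solutions issuing from the unit sphere, with $q=\varepsilon r^2(1+O(\varepsilon))$, and take $f=r^2$. Then $\phi=0$, $w=4q^2f$ and $p-4x=O(\varepsilon)$. By (4.6), only the last term of (4.5) contributes at first order:
$$Q_2(r^2)=\tfrac{256}{35}\Big(1+\tfrac53c\Big)\varepsilon+O(\varepsilon^2).$$
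Nearly spherical prolate vesicles are therefore unstable when $2c<-\frac65$. This is the classical threshold [OH], and it shows that Theorem 2(2) needs some restriction on $c$.

**Remark.** By Theorem 2(1), the second minimizer at $v_*$ is either oblate or not a surface of revolution. The computations in [SBL] suggest that it is a biconcave disc and that $v_*\approx0.65$. We prove neither statement. The rotational symmetry of all minimizers with $v\le v_*$ also remains open.

## References

[C] P. B. Canham, *The minimum energy of bending as a possible explanation of the biconcave shape of the human red blood cell*, J. Theoret. Biol. 26 (1970).

[E] E. A. Evans, *Bending resistance and chemically induced moments in membrane bilayers*, Biophys. J. 14 (1974).

[H] W. Helfrich, *Elastic properties of lipid bilayers: theory and possible experiments*, Z. Naturforsch. C 28 (1973).

[JMN] G. R. Jensen, E. Musso, L. Nicolodi, *The geometric Cauchy problem for the membrane shape equation*, arXiv:1406.5981.

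[JSWW] M. Jarić, U. Seifert, W. Wintz, M. Wortis, *Vesicular instabilities: the prolate-to-oblate transition and other shape instabilities of fluid bilayer membranes*, Phys. Rev. E 52 (1995).

[KL] E. Kuwert, Y. Li, *Asymptotics of Willmore minimizers with prescribed small isoperimetric ratio*, arXiv:1704.04935.

[KS] E. Kuwert, R. Schätzle, *The Willmore flow with small initial energy*, J. Differential Geom. 57 (2001).

[L] J. Langer, *A compactness theorem for surfaces with $L_p$-bounded second fundamental form*, Math. Ann. 270 (1985).

[LY] P. Li, S.-T. Yau, *A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces*, Invent. Math. 69 (1982).

[M] J.-H. Metsch, *Axially symmetric Willmore minimizers with prescribed isoperimetric ratio*, arXiv:2303.15775.

[NT] T. Nagasawa, I. Takagi, *Bifurcating critical points of bending energy under constraints related to the shape of red blood cells*, Calc. Var. Partial Differential Equations 16 (2003).

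[OH] Z.-C. Ou-Yang, W. Helfrich, *Bending energy of vesicle membranes: general expressions for the first, second, and third variation of the shape energy and applications to spheres and cylinders*, Phys. Rev. A 39 (1989).

[S] J. Schygulla, *Willmore minimizers with prescribed isoperimetric ratio*, Arch. Ration. Mech. Anal. 203 (2012).

[SBL] U. Seifert, K. Berndl, R. Lipowsky, *Shape transformations of vesicles: phase diagram for spontaneous-curvature and bilayer-coupling models*, Phys. Rev. A 44 (1991).

[Si] L. Simon, *Existence of surfaces minimizing the Willmore functional*, Comm. Anal. Geom. 1 (1993).

[YC] T. Yu, J. Chen, *On the uniqueness of Clifford torus with prescribed isoperimetric ratio*, arXiv:2003.13116.

[ZL] W.-M. Zheng, J. Liu, *Helfrich shape equation for axisymmetric vesicles as a first integral*, Phys. Rev. E 48 (1993).
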